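\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\tu}{\tilde u}

\begin{document}

\title[Inviscid damping for the $\beta$-plane equation on $\R^2$]{Nonlinear inviscid damping near Couette flow for the $\beta$-plane equation on the whole plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time dynamics near Couette flow for the inviscid $\beta$-plane equation on $\R^2$. For the Euler equation ($\beta=0$), it is known that arbitrarily small analytic perturbations may fail to decay in this geometry. We prove that every $\beta\neq0$ restores asymptotic stability. For small localized perturbations in Gevrey class $1/s$, $s>\frac12$, with no condition on sign, circulation or symmetry, the velocity perturbation decays like $t^{-1}\log t$ in $L^\infty$ and like $t^{-1+2/p}$ in $L^p$ for $p>2$. The vorticity scatters after a logarithmic correction, and every fluid particle converges to a fixed latitude. Moreover, the $L^\infty$ rate is optimal up to the logarithm, and the kinetic energy of the perturbation does not decay in general. The proof uses conservation of potential vorticity to write the non-integrable long wave part of the vertical velocity as a time derivative.
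\end{abstract}

\maketitle

\section{Introduction}

Large-scale flows in atmospheres and oceans are shaped by the shear of zonal currents and by the variation of the Coriolis force with latitude. The simplest model containing both effects is the $\beta$-plane equation near Couette flow. In this model the fluid transports its potential vorticity, which is the sum of the vorticity and $\beta y$. If the velocity is written as $(y,0)+u$ with $u=(u_1,u_2)$, then $\omega=\pa_xu_2-\pa_yu_1$ solves
\begin{equation}\label{eq}
\pa_t\omega+y\pa_x\omega+u\cdot\nabla\omega+\beta u_2=0,\qquad u=(-\pa_y,\pa_x)\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_{in}.
\end{equation}
Our domain is the whole plane $\R^2$. The problem is whether a small localized disturbance is damped, that is, whether $u(t)\to0$ although there is no viscosity.

We first recall what is known when the flow is periodic in $x$. For $\beta=0$, Bedrossian and Masmoudi \cite{BM} proved nonlinear inviscid damping on $\T\times\R$ in Gevrey class $1/s$ with $s>\frac12$. Deng and Masmoudi \cite{DM} proved long time instability at lower Gevrey regularity, and Lin and Zeng \cite{LZ} constructed non-shear steady states in low Sobolev spaces. For damping in a channel, see \cite{IJ1,IJ2,MZ,HIZ}. For $\beta\ne0$, linear damping was studied in \cite{WeiZZ} and traveling waves in \cite{LWZZ}. Wang, Zhang and Zhu \cite{WZZ} determined the periods and the values of $\beta$ for which traveling waves exist near Couette flow in a channel. They also extended the theorem of \cite{BM} to \eqref{eq} on $\T\times\R$. There the Coriolis term is an error to be absorbed, and the conclusion is the same as for $\beta=0$.

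The situation on $\R^2$ is different, since there are arbitrarily long waves in $x$. For $\beta=0$, Guo and Luo \cite{GL} found a dichotomy for integrable bounded vorticity with finite second moment. Small nonnegative perturbations are damped. On the other hand,
\begin{equation}\label{GL}
\liminf_{t\to\infty}\|u(t)\|_{L^p(\R^2)}>0,\qquad 2<p\le\infty,
\end{equation}
for every nonzero $\omega_{in}\le0$, however small and smooth. They also showed that scattering of the vorticity can fail for nonnegative data which are arbitrarily small in Gevrey classes. Thus the theorem of \cite{BM} has no analogue on $\R^2$ for the Euler equation. With viscosity, stability holds under a threshold which vanishes in the inviscid limit, see for instance \cite{LLZ}.

For $\beta\neq0$, long waves are dispersive Rossby waves. Elgindi, Pusateri and Widmayer \cite{EW,PW} used this to prove stability of the fluid at rest. Near Couette flow, Bedrossian, Flynn and Iyer \cite{BFI} combined dispersion with mixing and obtained decay on compact sets, in the moving frame, for the \emph{linearized} equation on $\R^2$. We know of no result on the asymptotic stability for the nonlinear equation \eqref{eq} on $\R^2$. This leaves two questions.\smallskip

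{\bf Q1.} {\it Does the Coriolis force remove the obstruction \eqref{GL}? That is, is Couette flow asymptotically stable on $\R^2$ for $\beta\ne0$, at the regularity which suffices on $\T\times\R$?}

{\bf Q2.} {\it If so, in which norms does the perturbation decay, and how fast?}\smallskip

We normalize the Fourier transform by $f(x,y)=\iint\hat f(k,\eta)e^{i(kx+\eta y)}dkd\eta$ and write $\xi=(k,\eta)$. Our main result answers {\bf Q1} positively.

\begin{Theorem}\label{thm1}
Let $\beta\neq0$, $\frac12<s<1$ and $\lambda_0>0$. There exists $\ep_0=\ep_0(\beta,s,\lambda_0)>0$ such that if $\ep\le\ep_0$ and $\omega_{in}$ is a real function with
\begin{equation}\label{data}
|\hat\omega_{in}(\xi)|\le\ep e^{-\lambda_0|\xi|^s},\qquad \xi\in\R^2,
\end{equation}
then \eqref{eq} has a global classical solution. It is unique among solutions with $\omega\in L^\infty_{loc}([0,\infty);H^3)$ and $u\in L^\infty_{loc}([0,\infty);L^4)$. With $\ell(t)=\log(2+t)$, the following hold for $t\ge0$.

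$(1)$ The velocity is damped: for $2<p<\infty$,
\[
\|u(t)\|_{L^\infty}\lesssim\frac{\ep\,\ell(t)}{1+t},\qquad
\|u(t)\|_{L^p}\lesssim_p\frac{\ep}{(1+t)^{1-2/p}},\qquad
\|\pa_xu_2(t)\|_{L^\infty}\lesssim\frac{\ep\,\ell(t)^4}{(1+t)^2}.
\]

$(2)$ The vorticity scatters. There exist $f_\infty$ with $|\hat f_\infty(\xi)|\lesssim\ep e^{-\lambda_0|\xi|^s/16}$, and $\Phi(t,x,y)$ with $|\Phi|\lesssim\ep\,\ell(t)^4$ and $|\pa_x\Phi|\lesssim\ep$, such that
\[
\big\|\omega\big(t,x+ty+\Phi(t,x,y),y\big)-f_\infty(x,y)\big\|_{L^\infty(\R^2)}\lesssim\frac{\ep\,\ell(t)^4}{1+t}.
\]

$(3)$ For the fluid particle $(X(t),Y(t))$ starting from any point $(x,y)$, there exists $Y_\infty=y+O(\ep)$ such that
\[
|Y(t)-Y_\infty|\lesssim\frac{\ep\,\ell(t)^4}{1+t},\qquad |X(t)-x-tY_\infty|\lesssim\ep\,\ell(t)^4.
\]
\end{Theorem}

\begin{remark}
$(1)$ Condition \eqref{data} holds if $(1+x^2+y^2)\omega_{in}$ is small in the Gevrey norm $\|e^{\lambda_0|\xi|^s}\hat f\|_{L^2}$. It allows compactly supported data of either sign and of nonzero circulation. By \eqref{GL}, the theorem is false for $\beta=0$.

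$(2)$ The range $s>\frac12$ is that of \cite{BM,WZZ}. We do not treat the endpoint $s=\frac12$, and we do not claim that the powers of $\ell(t)$ are optimal.

$(3)$ Our estimates are nonlinear and uniform in space. We do not recover the faster local decay of $u_2$ which \cite{BFI} extracts from oscillatory integrals in the linear problem.
\end{remark}

The next result completes the answer to {\bf Q2}. It shows that the $L^\infty$ rate is sharp up to the logarithm, and that $p>2$ is necessary.

\begin{Theorem}\label{thm2}
Let $\beta,s,\lambda_0$ be as above. Let $g\in L^1(\R^2)$ be real, with $|\hat g(\xi)|\le e^{-\lambda_0|\xi|^s}$ and $\int_\R g(x,\cdot)dx\not\equiv0$. Then for $\ep>0$ small enough, the solution with $\omega_{in}=\ep g$ satisfies
\[
\liminf_{t\to\infty}\,t\|u(t)\|_{L^\infty}>0,\qquad \liminf_{t\to\infty}\|u(t)\|_{L^2}\in(0,\infty].
\]
\end{Theorem}

Let us explain the difficulty and the idea of the proof. In the variables $(x-ty,y)$, the velocity of the mode $(k,\eta)$ peaks at the time $t=\eta/k$. On $\T\times\R$, a mode peaking at time $t$ has $|\eta|\ge t$, and regularity makes it negligible. On $\R^2$, the modes with $|\eta|\sim1$ and $|k|\sim1/t$ peak at every large time $t$. Because of them, $\|\hat u_2(t)\|_{L^1}$ is of size $\ep/t$ already in the linear problem, for any $\beta$. This is not integrable in time, so the size of $\hat u_2$ does not control the vertical displacement of the fluid.

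If $\beta\neq0$, however, \eqref{eq} says that $u_2$ is the material derivative of $-\omega/\beta$. The non-integrable part of $u_2$ is then the time derivative of the large-scale part of the vorticity. The latter is small, since it occupies a small set of frequencies. We use this fact twice. It bounds the displacement, and it gives a normal form, in the sense of Shatah \cite{Sh}, which removes the critical term from the vorticity equation. No dispersive estimate is needed, so we never differentiate the Rossby phase, which is singular like $1/k$.

The argument is carried out in a variant of the coordinates of \cite{BM}. There is no zonal mean on $\R^2$, so we build the coordinates from a Lagrangian label instead. As in \cite{BM}, the Gevrey radius decreases in time, but we do not need the echo multipliers of that paper. Frequencies $|\xi|\lesssim t^2$ are treated by pointwise bounds in Fourier space. Higher frequencies are treated by a Gevrey energy estimate of the type in \cite{LO}. The two ranges overlap precisely because $s>\frac12$.

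Section 2 introduces the coordinates and the function spaces. In Section 3, we state the bootstrap proposition and estimate the nonlinear terms. The bootstrap is closed in Section 4, and the two theorems are proved in Section 5.

\section{The change of coordinates and the function spaces}

From now on we translate time so that the data are given at $t=1$. Implicit constants may depend on $\beta,s,\lambda_0$.

Let $z$ be transported by the flow, with $z=x-y$ at $t=1$, and let $v=(x-z)/t$. We write
\begin{equation}\label{coord}
x=z+tv,\qquad y=v+H(t,z,v).
\end{equation}
We will solve the equations in the variables $(z,v)$ first, and then define the solution of \eqref{eq} through \eqref{coord}. Put
\[
D=\pa_v-t\pa_z,\quad \nabla_L=(\pa_z,D),\quad\Delta_L=\pa_z^2+D^2,\quad h=DH=H_v-tH_z,\quad J=1+h,
\]
\[
\{H,f\}=H_zf_v-H_vf_z=H_zDf-h\pa_zf=D(H_zf)-\pa_z(hf).
\]
For the unknowns $\Om=J\omega$, $H$ and $u$, the system is
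\begin{gather}
\pa_zu_2-Du_1=\Om+\{H,u_2\},\qquad \pa_zu_1+Du_2=\{H,u_1\},\label{ell}\\
\pa_t\Om+\pa_v(V\Om)+\beta Ju_2=0,\qquad \pa_tH+V(1+H_v)=u_2,\qquad V:=\frac{H+u_1}{t},\label{evo}
\end{gather}
with $H(1)=0$ and $\Om(1)=\Om_{in}(z,v):=\omega_{in}(z+v,v)$. Since $\hat\Om_{in}(k,\eta)=\hat\omega_{in}(k,\eta-k)$, we have
\begin{equation}\label{data2}
|\hat\Om_{in}(\xi)|\le\ep e^{-\lambda_0|\xi|^s/2}.
\end{equation}

\begin{lemma}\label{lem-coord}
$(1)$ The second equation in \eqref{ell} and the definition of $V$ imply
\begin{equation}\label{identity}
D\big(u_2-V(1+H_v)\big)-H_z=-\pa_v(VJ).
\end{equation}

$(2)$ Let $(\Om,H,u)$ be a classical solution of \eqref{ell}--\eqref{evo} with $|h|\le\frac12$. Then \eqref{coord} is a diffeomorphism of $\R^2$ with Jacobian $J$, and the material derivative is $\pa_t+V\pa_v$. As functions of $(t,x,y)$, $\omega=\Om/J$ and $u$ satisfy $\operatorname{div}u=0$, $\operatorname{curl}u=\omega$ and the evolution equation in \eqref{eq}.
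\end{lemma}

\begin{proof}
(1) Substituting $u_1=tV-H$ gives $Du_2=H_z-tV_z(1+H_v)+tH_zV_v$. Also $D(V(1+H_v))=(V_v-tV_z)(1+H_v)+Vh_v$. Subtract, and use $1+H_v-tH_z=J$.

(2) At fixed $x$, we have $\pa y/\pa v=J\ge\frac12$, so \eqref{coord} is a diffeomorphism, and
\begin{equation}\label{chain}
\pa_y=J^{-1}D,\qquad\pa_x=\pa_z-J^{-1}H_zD.
\end{equation}
Hence \eqref{ell} states that $J\operatorname{curl}u=\Om$ and $J\operatorname{div}u=0$. The operator $\pa_t+V\pa_v$ sends $x$ to $v+tV=y+u_1$ and $y$ to $u_2$, so it is the material derivative. By \eqref{identity}, $\pa_tJ=DH_t-H_z=-\pa_v(VJ)$. Thus the equation for $\Om$ becomes $(\pa_t+V\pa_v)\omega+\beta u_2=0$.
\end{proof}

In what follows, $\xi=(k,\eta)$ is dual to $(z,v)$, and
\[
\La=(1+|\xi|^2)^{1/2},\qquad\zeta=(k,\eta-kt),\qquad r=\frac{|k|}{|\zeta|},\qquad L=1+\log t.
\]
The symbol of $\nabla_L$ is $i\zeta$. We often use the elementary inequalities
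\begin{equation}\label{elem}
t|k|\le|\eta|+|\zeta|,\qquad|\eta|\le(1+tr)|\zeta|,\qquad|k|+|\eta|\le3t|\zeta|.
\end{equation}
The letter $Q$ denotes a unit square in the $\xi$-plane, and $\La_Q=\min_Q\La$.

\begin{lemma}\label{lem-int}
Uniformly in $Q$, for $1<p<2$,
\[
\int_Q\frac{d\xi}{|\zeta|}\lesssim\frac Lt,\quad\int_Q\frac{d\xi}{|\zeta|^p}\lesssim_pt^{p-2},\quad\int_Qr\,d\xi\lesssim\frac{\La_Q}t,\quad\big|Q\cap\{|\zeta|\le t^{-1/2}\}\big|\lesssim t^{-3/2}.
\]
Uniformly in $\xi$, for $0<c<1$, we have $\int_1^tr\,d\tau\lesssim L$ and $\int_1^\infty r\tau^{-c}d\tau\lesssim_c1$.
\end{lemma}

\begin{proof}
The set $Q\cap\{|\zeta|\le\rho\}$ has measure at most $\min\{\pi\rho^2,2\rho/t,1\}$. This gives the first, second and fourth bounds. The third follows from the first and $r\le t^{-1}(1+|\eta|/|\zeta|)$. The last two follow from $r(\tau)=(1+(\tau-\eta/k)^2)^{-1/2}$ and H\"older's inequality.
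\end{proof}

Define the Gevrey multiplier by
\[
A(t,\xi)=e^{\lambda(t)\La^s},\qquad\lambda(t)=\lambda_*\Big(1+\frac1L\Big),\qquad\lambda_*=\frac{\lambda_0}8,
\]
so that $\lambda'=-\lambda_*/(tL^2)$. A \emph{weight} is a function $m(t,\La)>0$ such that $m(t,\La)\lesssim m(t,\La')$ for $\frac12\le\La/\La'\le2$, uniformly in $t$. Set
\[
\|f\|_{X_p(m)}=\sup_Q\Big\|\frac{A\hat f}m\Big\|_{L^p(Q)},\qquad B(m)=X_\infty(m),\qquad W(m)=X_1(m),\qquad\|f\|_\sigma=\|\La^\sigma A\hat f\|_{L^2}.
\]
\emph{We write $f\in X_p(m)$ to mean $\|f\|_{X_p(m)}\lesssim1$ uniformly in time.} These norms depend only on $|\hat f|$. We have $B(m)\subset W(m)$ and $W(m)\cap W(m')\subset W(\min\{m,m'\})$. If $f\in W(m)$, then $\hat f$ is bounded in $L^1$ by $Cm(t,1)$, and the same holds for each derivative of $f$.

\begin{lemma}\label{lem-prod}
Let $m_1\star m_2=m_1(t,\La)m_2(t,1)+m_1(t,1)m_2(t,\La)$. If $\frac1{p_1}+\frac1{p_2}=1+\frac1p$, then
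\[
\|fg\|_{X_p(m_1\star m_2)}\lesssim\|f\|_{X_{p_1}(m_1)}\|g\|_{X_{p_2}(m_2)}.
\]
Moreover, $\|fg\|_\sigma\lesssim_\sigma\|f\|_\sigma\|g\|_{W(1)}+\|f\|_{W(1)}\|g\|_\sigma$ for $\sigma\ge0$. In each term of the last bound, the factor measured in $\|\cdot\|_\sigma$ is the one of higher frequency.
\end{lemma}

\begin{proof}
Let $\xi=\xi_1+\xi_2$ and $\La_j=\La(\xi_j)$. By symmetry, assume $\La_2\le\La_1$. Then $\La\le\La_1+\La_2$ and $(\La_1+\La_2)^s\le\La_1^s+s\La_2^s$. Since $s<1$, for every $M$,
\begin{equation}\label{gain}
A(\xi)\le e^{\lambda(\La_1+\La_2)^s}\lesssim_MA(\xi_1)A(\xi_2)\min\{\La_1,\La_2\}^{-M}.
\end{equation}
Also $\La/2\le\La_1\le2\La\La_2$, so $m_1(t,\La_1)m_2(t,\La_2)\lesssim m_1(t,\La)m_2(t,1)\La_2^C$. Apply Young's inequality with $\xi$ and $\xi_2$ restricted to unit squares. The sum over the squares for $\xi_2$ converges by \eqref{gain}. The second estimate follows from \eqref{gain} and $L^2*L^1\subset L^2$.
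\end{proof}

The decrease of $\lambda$ gains $s$ derivatives in time integrals.

\begin{lemma}\label{lem-CK}
Let $m$ be a weight which is nondecreasing in $t$, and let $p\in\{1,\infty\}$. If $G\in X_p\big(m\La^s/(tL^2)\big)$, then the function with Fourier transform $\int_1^t|\hat G(\tau)|d\tau$ belongs to $X_p(m)$.
\end{lemma}

\begin{proof}
On $Q$ we have $A(t)\le A(\tau)e^{-(\lambda(\tau)-\lambda(t))\La_Q^s}$, and
\[
\int_1^t\La_Q^s|\lambda'(\tau)|e^{-(\lambda(\tau)-\lambda(t))\La_Q^s}d\tau\le1.\qedhere
\]
\end{proof}

Finally we solve \eqref{ell}. Write
\[
U=(-D,\pa_z)\Delta_L^{-1}\Om,\qquad\tu=u-U.
\]

\begin{lemma}\label{lem-ell}
Let $\|\Om\|_{B(1)}<\infty$, and let $\|\nabla_LH\|_{W(1)}$ be small enough, depending on $\sigma$. Then \eqref{ell} has a unique solution with $\hat u\in L^1$. It satisfies
\begin{gather}
|\hat\tu|\lesssim r|\widehat{hu}|+|\widehat{H_zu}|,\label{tu}\\
\|u\|_{W(1)}\lesssim\frac Lt\|\Om\|_{B(1)},\qquad\|\hat u\|_{L^p}\lesssim_pt^{1-2/p}\|\Om\|_{B(1)}\quad(1<p<2),\label{ell1}\\
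\|\nabla_Lu\|_{W(1)}\lesssim\|\Om\|_{W(1)},\qquad\|\nabla_Lu\|_\sigma\lesssim\|\Om\|_\sigma+\|\Om\|_{W(1)}\|\nabla_LH\|_\sigma.\label{ell2}
\end{gather}
\end{lemma}

\begin{proof}
System \eqref{ell} is equivalent to
\[
u=U+(-D,\pa_z)\Delta_L^{-1}\{H,u_2\}+\nabla_L\Delta_L^{-1}\{H,u_1\}.
\]
The form $\{H,f\}=D(H_zf)-\pa_z(hf)$ gives \eqref{tu}, and shows that $u=U+T_1(\nabla_LH\otimes u)$ with a bounded multiplier $T_1$. By Lemma \ref{lem-prod} and Young's inequality, the Neumann series converges in $W(1)$ and in the norms $\|\hat{\,\cdot\,}\|_{L^p}$. Since $|\hat U|\le|\hat\Om|/|\zeta|$, Lemma \ref{lem-int} gives \eqref{ell1}.

The form $\{H,f\}=H_zDf-h\pa_zf$ gives $\nabla_Lu=T_2\Om+T_3(\nabla_LH\otimes\nabla_Lu)$ with bounded multipliers $T_2,T_3$. Put $\delta=\|\nabla_LH\|_{W(1)}$. The terms $a_j$ of the corresponding Neumann series satisfy
\[
\|a_{j+1}\|_{W(1)}\lesssim\delta\|a_j\|_{W(1)},\qquad\|a_{j+1}\|_\sigma\lesssim\delta\|a_j\|_\sigma+\|\nabla_LH\|_\sigma\|a_j\|_{W(1)}.
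\]
Summing over $j$ proves \eqref{ell2}.
\end{proof}

\section{The normal form and the nonlinear terms}

To make the a priori estimates rigorous, we truncate the evolution. Let $\Pi$ be the Fourier projection onto $\{\La\le n\}$, and consider
\begin{equation}\label{gal}
\Om_t=-\Pi\big[\pa_v(V\Om)+\beta Ju_2\big],\qquad H_t=\Pi\big[u_2-V(1+H_v)\big],\qquad(\Om,H)(1)=(\Pi\Om_{in},0).
\end{equation}
Here $u$ is given by Lemma \ref{lem-ell} and $V=(H+u_1)/t$. We have $\Pi\Om=\Om$, $\Pi H=H$ and $\Pi U=U$. By \eqref{identity} and $tH_z=H_v-h$,
\begin{equation}\label{gal2}
h_t=-\Pi\pa_v(VJ),\qquad(tH_z)_t=\Pi\pa_v(u_2-tVH_z).
\end{equation}

The system \eqref{gal} is locally solvable in the space of pairs with $\hat\Om,\,|\xi|\hat H\in L^\infty$, supported in $\{\La\le n\}$. Indeed, the term $\beta U_2$ is removed by the unimodular factor $e^{i\Theta}$, where
\begin{equation}\label{phase}
\Theta(t,\xi)=\beta\int_1^t\frac{k}{k^2+(\eta-k\tau)^2}\,d\tau.
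\end{equation}
The other terms are locally Lipschitz in this space as long as $\|\widehat{\nabla_LH}\|_{L^1}$ is small. To see this, use $|\xi||\hat U|\le3t|\hat\Om|$, $\hat u,\hat V\in L^1$ and $L^1*L^\infty\subset L^\infty$. Picard iteration gives a real solution for which $e^{-i\Theta}\hat\Om$ and $|\xi|\hat H$ are Lipschitz in $t$ with values in $L^\infty$. In particular, the norms below are finite and continuous in $t$, and the solution continues as long as the bounds below hold.

Fix
\[
c=\frac{2s-1}{10},\qquad q\in\Big(\frac1s,2\Big),
\]
and a large number $\sigma$, which depends only on $s$ and is chosen after Lemma \ref{lem-tail}. The bootstrap hypotheses on $[1,T]$ are
\begin{align*}
&\text{(B1)}\quad\|\Om\|_{B(1)}\le\ep_1,\\
&\text{(B2)}\quad\|H_v\|_{B(\La L)}+\|h\|_{B(\La^{1/2}L^3)}\le\ep_1,\\
&\text{(B3)}\quad E(t):=\|(\Om,h,H_z)\|_\sigma\le\ep_1t^{q\sigma+5},\\
&\text{(B4)}\quad\|H\|_{W(\La^{-s}L^3)}+\|\nabla_LH\|_{W(1)}\le\ep_1.
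\end{align*}

\begin{proposition}[Bootstrap]\label{prop-boot}
If $\ep_1$ is small enough and {\rm(B1)--(B4)} hold on $[1,T]$, then they hold with $\ep_1$ replaced by $C(\ep+\ep_1^2)$. The smallness threshold and the constant $C$ do not depend on $n$, $T$ or $\ep$.
\end{proposition}

We assume (B1)--(B4) in this section and the next. All constants are independent of $n$ and $T$.

\begin{lemma}\label{lem-first}
Let $m_0=L^4t^{-1}\big(\min\{\La/t,\La^{-s}\}+t^{-1}\big)$. Then
\begin{gather}
u\in W(\ep_1L/t),\qquad\nabla_Lu\in W(\ep_1),\qquad\|\nabla_Lu\|_\sigma\lesssim E,\label{f1}\\
A|\hat H|\lesssim\frac{\ep_1\La L^3}{|\eta|+t|k|},\qquad H\in W(\ep_1\La L^4/t),\qquad V\in W(\ep_1m_0),\label{f2}\\
hu\in B(\ep_1^2\La^{1/2}L^4/t),\qquad H_zu\in B(\ep_1^2\La L^4/t^2),\label{f3}\\
\tu\in W(\ep_1^2\La^{3/2}L^4/t^2)\cap W(\ep_1^2\La^{1/2}t^{-5/4}).\label{f4}
\end{gather}
Moreover, $m_0(t,1)\approx L^4t^{-2}\lesssim m_0(t,\La)$, and
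\begin{equation}\label{m0}
\La m_0+\La L^4t^{-2}\lesssim\La^st^{-1-4c}\qquad\text{for }\La\le4t^2.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lem-ell} gives \eqref{f1}. By (B2), $H_v$ and $tH_z=H_v-h$ belong to $B(\ep_1\La L^3)$. This gives the pointwise bound in \eqref{f2} and, with Lemma \ref{lem-prod}, the bounds \eqref{f3}. The second bound in \eqref{f2} follows from $|\zeta|\le2(|\eta|+t|k|)$ and Lemma \ref{lem-int}. Combined with (B4) and \eqref{f1}, it gives the bound on $V$.

The first bound in \eqref{f4} follows from \eqref{tu}, \eqref{f3} and $\int_Qr\lesssim\La_Q/t$. We also have $\tu\in W(\ep_1^2L/t)$ by \eqref{tu}, (B4) and \eqref{f1}. The geometric mean of the two weights, with exponents $\frac13$ and $\frac23$, is $\ep_1^2\La^{1/2}L^2t^{-4/3}$. This proves \eqref{f4}.

Finally, let $\theta=\frac{2s-1}{1+s}\ge5c$. Then $\min\{\La/t,\La^{-s}\}\le(\La/t)^\theta\La^{-s(1-\theta)}=\La^{s-1}t^{-\theta}$. For $\La\le4t^2$ we have $\La t^{-2}\lesssim\La^st^{-2s}=\La^st^{-1-10c}$. These two bounds give \eqref{m0}.
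\end{proof}

For $\La\ge4t^2$, all nonlinear terms are negligible because of (B3). By a \emph{nonlinear expression} we mean a finite sum of terms built from $\Om,H,u$ by products and by Fourier multipliers with symbols $O((t\La)^j)$, where each term contains at least one product.

\begin{lemma}\label{lem-tail}
Let $G$ be a nonlinear expression. If $\sigma$ is large enough, depending only on $q$ and the form of $G$, then $A|\hat G|\lesssim\ep_1^2\La^{-10}$ for $\La\ge4t^2$.
\end{lemma}

\begin{proof}
Let $\mu=\min\{1,t^q/\La\}$. Say that $f$ has order $j$ if
\[
A|\hat f|\lesssim(t\La)^j|\xi|^{-1}\qquad\text{and}\qquad f\in W\big((t\La)^j\mu^\sigma\big).
\]
The functions $\Om/\ep_1$, $H/\ep_1$ and $u/\ep_1$ have an order which is independent of $\sigma$. Indeed, the first condition follows from (B1), \eqref{f2}, \eqref{tu}, \eqref{f3} and $|\zeta|^{-1}\le3t|\xi|^{-1}$. For $\La\le2t^q$, the second follows from (B1), \eqref{f1} and \eqref{f2}. For $\La\ge2t^q$, it follows from (B3), \eqref{f1} and the Cauchy--Schwarz inequality on $Q$, since there $|\hat H|+|\hat u|\lesssim t(|\widehat{\nabla_LH}|+|\widehat{\nabla_Lu}|)$.

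A multiplier with symbol $O((t\La)^j)$ raises the order by $j$. Now let $f$ and $g$ have order $j$. Split $f=f^\flat+f^\sharp$, where $\hat f^\flat=1_{\{\La\le2\}}\hat f$, and do the same for $g$. By interpolation between the two conditions, and since $|\xi|^{-1}\in L^{3/2}_{loc}$,
\[
f^\sharp,g^\sharp\in X_3\big((t\La)^j\mu^{\sigma/3}\big),\qquad f^\flat,g\in X_{3/2}\big((t\La)^j\mu^{\sigma/3}\big).
\]
Lemma \ref{lem-prod} gives $fg\in W((t\La)^{2j}\mu^\sigma)$ and
\begin{equation}\label{tailprod}
fg-f^\flat g^\flat=f^\sharp g+f^\flat g^\sharp\in B\big((t\La)^{2j}\mu^{\sigma/3}\big).
\end{equation}
The Fourier transform of $f^\flat g^\flat$ is supported in $\{\La<4\}$ and is $O(t^{2j}|\xi|^{-1})$. So $fg$ has order $2j+1$.

Apply \eqref{tailprod} to the outermost product in each term of $G$. For $\La\ge4t^2$ we get
\[
A|\hat G|\lesssim\ep_1^2(t\La)^{j'}\mu^{\sigma/3}\lesssim\ep_1^2\La^{2j'-(1-q/2)\sigma/3},
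\]
with $j'$ independent of $\sigma$. Since $q<2$, the lemma follows.
\end{proof}

The lemma is applied below to finitely many explicit expressions. We fix $\sigma$ large enough for all of them, and such that $t^5(t^q/\La)^\sigma\le\La^{-10}$ for $\La\ge4t^2$.

We now introduce the normal form. The equation for $\Om$ reads
\begin{equation}\label{N0}
\Om_t+\beta U_2=N_0:=-\Pi\big[\pa_v(V\Om)+\beta hu_2+\beta\tu_2\big].
\end{equation}
By \eqref{f3}, the term $\beta hu_2$ decays only like $1/t$, and we must remove it. Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Let $P$ be the multiplier with symbol $\chi(t|\zeta|^2)$, and define
\[
w=P\Om,\qquad F=\Om-\Pi D(Hw).
\]
Since $D(Hw)=hw+HDw$, we obtain from \eqref{N0} and \eqref{gal} that
\begin{equation}\label{NK}
F_t+\beta U_2=N,\qquad(tH)_t=tU_2-U_1+tK,
\end{equation}
where
\begin{align*}
N&=-\Pi\big[\pa_v(V\Om)+\beta\tu_2+h(\beta u_2+w_t)+h_tw+H_tDw+H\pa_t(Dw)\big],\\
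K&=\Pi\big[\tu_2-t^{-1}\tu_1-VH_v\big].
\end{align*}
The point is that $\beta u_2+w_t$ decays faster than $u_2$. We call $G$ \emph{admissible} if
\[
A|\hat G|\lesssim\ep_1^2\big(\La^st^{-1-c}+rt^{-c}\big).
\]
By Lemmas \ref{lem-CK} and \ref{lem-int}, and since $A$ decreases in time, an admissible $G$ satisfies
\begin{equation}\label{adm}
A(t,\xi)\int_1^t|\hat G(\tau,\xi)|d\tau\lesssim\ep_1^2.
\end{equation}

\begin{proposition}\label{prop-N}
The functions $N$, $K$, $Hw$ and $\La^{-1/2}\pa_v(t^{-1}\tu_1+Vh)$ are admissible. Moreover, $F-\Om\in B(\ep_1^2)$.
\end{proposition}

\begin{proof}
After $\Om_t$ and $H_t$ are replaced using \eqref{gal}, the four functions are nonlinear expressions. By Lemma \ref{lem-tail}, it suffices to check admissibility at output frequencies $\La\le4t^2$, where \eqref{m0} holds. Products are estimated by Lemma \ref{lem-prod} throughout.\smallskip

\noindent{\bf Step 1.} {\it Transport terms.} By $V\in W(\ep_1m_0)$, (B1), (B2) and $m_0(t,1)\lesssim m_0$,
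\begin{equation}\label{tr}
\pa_v(V\Om),\quad VH_v,\quad\La^{-1/2}\pa_v(Vh)\ \in\ B(\ep_1^2L^3\La m_0).
\end{equation}
These are admissible by \eqref{m0}.\smallskip

\noindent{\bf Step 2.} {\it The correction $\tu$.} By \eqref{tu} and \eqref{f3},
\[
A|\hat\tu|\lesssim\ep_1^2L^4\big(r\La^{1/2}t^{-1}+\La t^{-2}\big).
\]
The second term is covered by \eqref{m0}. We have $r\La^{1/2}t^{-1}\le rt^{-1/2}$ if $\La\le t$, and $r\La^{1/2}t^{-1}\le\La^st^{-1-5c}$ if $\La\ge t$. So $\tu$ is admissible.

For $\La\le4t^2$, the same bound gives $A|\hat\tu|\lesssim\ep_1^2L^4\La^{1/2}/t$. Hence the Fourier transform of $\La^{-1/2}t^{-1}\pa_v\tu_1$ is $O(\ep_1^2L^4\La t^{-2}/A)$, which is admissible by \eqref{m0}. Together with Step 1, this proves the claims for $K$ and $\La^{-1/2}\pa_v(t^{-1}\tu_1+Vh)$.\smallskip

\noindent{\bf Step 3.} {\it The large-scale vorticity $w$.} The symbol of $P$ is supported in $S=\{|\zeta|\le t^{-1/2}\}$. On $S$, \eqref{elem} gives $\La\le4t^{1/2}$. Thus $A|\hat N_0|\lesssim\ep_1^2$ on $S$, by Steps 1 and 2 and \eqref{f3}. Also
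\[
|\pa_t\chi(t|\zeta|^2)|\lesssim\big(|\zeta|^2+t|k||\zeta|\big)1_S\lesssim\big(|\zeta|^2+|\eta||\zeta|\big)1_S\lesssim1_S.
\]
Therefore
\[
w_t=-\beta PU_2+w_*,\qquad w_*=(\pa_tP)\Om+PN_0,\qquad A(|\hat w|+|\hat w_*|)\lesssim\ep_11_S.
\]
Next, $\pa_t(Dw)=-\pa_zw+Dw_*-\beta DPU_2$, so its Fourier transform is $O(\ep_1(t^{-1/2}+r)1_S/A)$. On $S$ we have $r\lesssim t^{-1/2}|\zeta|^{-1}$ by \eqref{elem}. Lemma \ref{lem-int} now gives
\begin{equation}\label{w}
w,\ w_*,\ Dw,\ \pa_t(Dw)\ \in\ B(\ep_1)\cap W(\ep_1Lt^{-3/2}),\qquad Dw\in B(\ep_1t^{-1/2}).
\end{equation}

\noindent{\bf Step 4.} {\it The cancellation.} We have
\[
\beta u_2+w_t=\beta(1-P)U_2+\beta\tu_2+w_*.
\]
On the support of the symbol of $1-P$, $|\zeta|\gtrsim t^{-1/2}$. There \eqref{elem} gives $r\lesssim\min\{1,\La t^{-1/2}\}\le\La^{1/2}t^{-1/4}$. Since $|\hat U_2|=r|\hat\Om|/|\zeta|$, Lemma \ref{lem-int}, \eqref{f4} and \eqref{w} yield
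\[
\beta u_2+w_t\in W(\ep_1\La^{1/2}Lt^{-5/4}).
\]
By (B2), $h(\beta u_2+w_t)\in B(\ep_1^2\La^{1/2}L^4t^{-5/4})$, which is admissible.\smallskip

\noindent{\bf Step 5.} {\it The remaining terms.} By \eqref{gal2}, \eqref{f2} and (B4), $h_t\in W(\ep_1\La m_0)$. By \eqref{gal}, \eqref{f1}, \eqref{f2} and \eqref{tr}, $H_t\in W(\ep_1L/t+\ep_1L^3\La m_0)$. With \eqref{w},
\[
h_tw\in B(\ep_1^2\La m_0),\qquad H_tDw\in B\big(\ep_1^2Lt^{-3/2}+\ep_1^2L^3\La m_0\big),
\]
and both are admissible.

It remains to estimate $Hg$ for $g\in\{w,Dw,\pa_t(Dw)\}$. Split $H=H'+H''$, where $\hat H''$ is the restriction of $\hat H$ to $\{|\eta|+t|k|\le1\}$. The pointwise bound in \eqref{f2} gives
\[
H'\in B(\ep_1L^3),\qquad H''\in X_{3/2}(\ep_1L^3t^{-2/3}).
\]
By \eqref{w} and interpolation, $g\in W(\ep_1Lt^{-3/2})\cap X_3(\ep_1Lt^{-1/2})$. Hence, at all frequencies,
\[
Hg\in B(\ep_1^2L^4t^{-7/6}).
\]
This is admissible because $c<\frac16$. We have now treated $Hw$ and every term of $N$. Finally, $hw\in B(\ep_1^2)$ by (B4) and \eqref{w}. So $F-\Om=-\Pi(hw+HDw)\in B(\ep_1^2)$.
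\end{proof}

\section{Proof of the bootstrap proposition}

Put $\ep_2=\ep+\ep_1^2$. We improve the four hypotheses in turn. Each step uses the improved bounds from the previous steps for the linear terms.

\begin{proof}[Proof of Proposition \ref{prop-boot}]
\noindent{\bf Step 1.} {\it Improvement of {\rm(B1)}.} Since $U_2=\pa_z\Delta_L^{-1}(F+\Pi D(Hw))$, the first equation in \eqref{NK} becomes
\[
F_t+\beta\pa_z\Delta_L^{-1}F=N-\beta\Pi\,\pa_zD\Delta_L^{-1}(Hw).
\]
The symbol of $\pa_zD\Delta_L^{-1}$ is bounded, so the right-hand side is admissible by Proposition \ref{prop-N}. The propagator of the left-hand side is $e^{i\Theta}$, and $F(1)=\Pi\Om_{in}$. By \eqref{adm} and $F-\Om\in B(\ep_1^2)$,
\begin{equation}\label{duhamel}
A\big|\hat\Om(t)-e^{i\Theta}\widehat{\Pi\Om_{in}}\big|\lesssim\ep_1^2.
\end{equation}
With \eqref{data2}, this gives $\Om,F\in B(\ep_2)$.\smallskip

\noindent{\bf Step 2.} {\it Improvement of {\rm(B2)}.} Here we use $\beta\ne0$. The term $tU_2$ cancels when the two equations in \eqref{NK} are combined:
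\[
\pa_t\Big[t\Big(H+\frac F\beta\Big)\Big]=\frac F\beta-U_1+t\Big(\frac N\beta+K\Big).
\]
Integrating in time and using Step 1 and \eqref{adm}, we get
\[
A|\hat H(t)|\lesssim\ep_2+\frac1t\int_1^tA(\tau)|\hat U_1(\tau)|d\tau.
\]
By \eqref{elem}, $A|\eta||\hat U_1|\lesssim\ep_2(1+tr)$. Lemma \ref{lem-int} then gives $A|\hat H_v|\lesssim\ep_2(\La+L)$, so $H_v\in B(\ep_2\La L)$.

Next, \eqref{gal2} can be written as
\[
h_t=-t^{-1}H_v-t^{-1}\pa_vU_1-\Pi\pa_v(t^{-1}\tu_1+Vh).
\]
We integrate the three terms in time. By Lemma \ref{lem-CK}, the first contributes to $B(\ep_2\La^{1-s}L^3)$. The Fourier transform of the second is $O(\ep_2(t^{-1}+r)/A)$, so it contributes to $B(\ep_2L)$. By Proposition \ref{prop-N} and \eqref{adm}, the third contributes to $B(\ep_1^2\La^{1/2})$. Since $1-s<\frac12$, we obtain $h\in B(\ep_2\La^{1/2}L^3)$.\smallskip

\noindent{\bf Step 3.} {\it Improvement of {\rm(B3)}.} Let $Z=(\Om,h,H_z)$ and $\mathbf A=\La^\sigma A$. By \eqref{N0} and \eqref{gal2},
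\[
Z_t+\Pi(VZ_v)=(-\beta U_2,0,0)+\Pi\mathcal R,
\]
where
\[
\mathcal R=-V_vZ+\big(-\beta hu_2-\beta\tu_2,\ -V_v,\ t^{-1}(\pa_vu_2-H_z)\big).
\]
The term $\beta U_2$ does not contribute to $dE^2/dt$, since $\pa_z\Delta_L^{-1}$ has a purely imaginary symbol. From $|\xi|\le3t|\zeta|$ and \eqref{f1},
\begin{equation}\label{gradV}
\|\nabla_{z,v}V\|_\sigma+t^{-1}\|\pa_vu_2\|_\sigma\lesssim E,\qquad V_v\in W(\ep_1).
\end{equation}
With Lemma \ref{lem-prod}, this bounds all terms of $\mathcal R$ other than $hu_2+\tu_2$ by $CE$ in $\|\cdot\|_\sigma$.

The Fourier transform of $hu_2+\tu_2$ is dominated by that of $\nabla_LH\otimes u$. The part with $\La\le4t^q$ is $O(\ep_1^2t^{q(\sigma+2)})$ in $\|\cdot\|_\sigma$, by \eqref{f3}. For the part with $\La\ge4t^q$, the higher of the two input frequencies has $|\xi|\ge t$. There $|\hat u|\le3|\widehat{\nabla_Lu}|$, so this part is $O(\ep_1E)$ by Lemma \ref{lem-prod} and \eqref{f1}. Thus
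\[
\|\mathcal R\|_\sigma\lesssim E+\ep_1^2t^{q(\sigma+2)}.
\]

For the transport term, integration by parts gives $|\langle\mathbf AZ,V\pa_v\mathbf AZ\rangle|\lesssim\|V_v\|_{L^\infty}E^2\lesssim E^2$. To estimate the commutator, let $\xi=\xi_1+\xi_2$, where $\xi_1$ is the frequency of $Z$ and $\xi_2$ is that of $V$. We have $|\nabla\mathbf A|\lesssim\La^{s-1}\mathbf A$. The mean value theorem and \eqref{gain} give
\[
|\mathbf A(\xi)-\mathbf A(\xi_1)||\eta_1|\lesssim
\begin{cases}
\La^{s/2}\La_1^{s/2}\mathbf A(\xi_1)A(\xi_2)\La_2^{-10},&\La_2\le\La_1/2,\\
|\xi_2|\mathbf A(\xi_2)A(\xi_1)\La_1^{-10},&\La_2>\La_1/2.
\end{cases}
\]
By \eqref{f2}, \eqref{gradV} and $Z\in W(\ep_1)$, it follows that
\[
|\langle\mathbf AZ,[\mathbf A,V]Z_v\rangle|\lesssim\ep_1L^4t^{-2}\|Z\|_{\sigma+s/2}^2+E^2.
\]
The time derivative of $\mathbf A$ contributes $-2|\lambda'|\|Z\|_{\sigma+s/2}^2$ to $dE^2/dt$, where $|\lambda'|=\lambda_*/(tL^2)$. For small $\ep_1$ we conclude that
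\[
\frac d{dt}E^2\le-|\lambda'|\|Z\|^2_{\sigma+s/2}+CE^2+C\ep_1^4t^{2q(\sigma+2)}.
\]
Since $qs>1$, there exists $C_*$ such that $|\lambda'|\La^s\ge C$ for $\La\ge C_*t^q$. At lower frequencies we use $Z\in B(\ep_2\La L^3)$, which follows from Steps 1 and 2. Hence
\[
\frac d{dt}E^2\lesssim\big\|1_{\{\La\le C_*t^q\}}\mathbf A\hat Z\big\|_{L^2}^2+\ep_1^4t^{2q(\sigma+2)}\lesssim\ep_2^2L^6t^{2q(\sigma+2)}\lesssim\ep_2^2t^{2q\sigma+8}.
\]
Since $E(1)\lesssim\ep$, we obtain $E\lesssim\ep_2t^{q\sigma+5}$. By \eqref{ell2}, \eqref{gradV} and the choice of $\sigma$, this also gives
\begin{equation}\label{high}
V_v,\ \nabla_LH\in W(\ep_2\La^{-10})\qquad\text{in the region }\La\ge4t^2.
\end{equation}

\noindent{\bf Step 4.} {\it Improvement of {\rm(B4)}.} By \eqref{gal},
\[
t^{-1}(tH)_t=\Pi\big[u_2-t^{-1}u_1-VH_v\big].
\]
Step 1 and \eqref{ell1} give $u\in W(\ep_2L/t)$. By (B4), $H_v\in W(\ep_1\La^{1-s}L^3)$, so $VH_v\in W(\ep_1^2L^3\La^{1-s}m_0)$. By \eqref{m0} and Lemma \ref{lem-tail}, $VH_v\in W(\ep_1^2/t)$. Lemma \ref{lem-CK} now yields
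\[
H\in W(\ep_2\La^{-s}L^3).
\]
Together with Step 2, this shows that \eqref{f2} holds with $\ep_2$ in place of $\ep_1$. In particular, $V\in W(\ep_2m_0)$.

Hence $h_t=-\Pi(V_v+\pa_v(Vh))\in W(\ep_2\La m_0)$. We use this with \eqref{m0} for $\La\le4t^2$, and we use \eqref{high} and Lemma \ref{lem-tail} for $\La\ge4t^2$. The result is $h_t\in W(\ep_2\La^st^{-1-c})$, so $h\in W(\ep_2)$ by Lemma \ref{lem-CK}. Finally,
\[
H_z=t^{-1}(H_v-h)\in W\big(\ep_2\La^{1-s}L^3/t+\ep_2\big).
\]
This weight is $O(\ep_2)$ for $\La\le4t^2$, because $2(1-s)<1$. The range $\La\ge4t^2$ is covered by \eqref{high}. Thus $\nabla_LH\in W(\ep_2)$, and the proof is complete.
\end{proof}

\section{Asymptotic stability of Couette flow and sharpness of the decay}

\begin{proof}[Proof of Theorem \ref{thm1}]
\noindent{\bf Step 1.} {\it Existence and uniqueness.} Take $\ep_1=C_0\ep$, with $C_0$ large and then $\ep$ small. By Proposition \ref{prop-boot} and continuity, the solution $(\Om^n,H^n,u^n)$ of \eqref{gal} is global. It satisfies (B1)--(B4), Lemma \ref{lem-first} and \eqref{duhamel} uniformly in $n$.

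All $(z,v)$-derivatives of $\Om^n,H^n,u^n,\Om^n_t,H^n_t$ are then uniformly bounded on bounded time intervals. Along a subsequence, $(\Om^n,H^n)$ converges locally uniformly, with all $(z,v)$-derivatives, to a limit $(\Om,H)$ with $|h|\le\frac12$. For fixed $t$, every limit point of $u^n(t)$ solves \eqref{ell} and lies in $L^4$, by \eqref{ell1}. Such a solution is unique, since in the variables $(x,y)$ it has prescribed curl and divergence. So $u^n(t)$ converges for every $t$, and by the same argument the limit $u$ is continuous in $t$.

The errors due to $\Pi$ tend to zero uniformly, because of the Gevrey bounds. Thus $(\Om,H,u)$ solves \eqref{ell}--\eqref{evo}, and it inherits all the bounds above. By Lemma \ref{lem-coord}, we obtain a global classical solution of \eqref{eq}. The map \eqref{coord} and its inverse have bounded derivatives of every order on bounded time intervals. Hence $\omega\in L^\infty_{loc}H^3$ and $u\in L^\infty_{loc}L^4$.

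Let $(\omega',u')$ be another solution in this class. The difference $\omega-\omega'$ solves the linearized equation with zero data and with source $-\operatorname{div}(u\omega-u'\omega')\in L^\infty_{loc}\dot H^{-1}$. Integrating along the lines $(k,\eta-kt)$, $k\neq0$, shows that $u-u'\in L^\infty_{loc}L^2$. The Coriolis term is skew-adjoint in $\dot H^{-1}$, so
\[
\frac d{dt}\|u-u'\|_{L^2}^2\lesssim(1+\|\nabla u'\|_{L^\infty})\|u-u'\|_{L^2}^2.
\]
Therefore $u=u'$.\smallskip

\noindent{\bf Step 2.} {\it Damping.} The first two estimates in (1) follow from \eqref{ell1}, the Hausdorff--Young inequality and $\frac12\le J\le\frac32$. From \eqref{f1}, \eqref{f2} and (B4) we also have
\begin{equation}\label{phys}
\|H\|_{L^\infty}+\|H_v\|_{L^\infty}+t\|V\|_{L^\infty}\lesssim\frac{\ep L^4}t,\qquad t\|H_z\|_{L^\infty}+\|\nabla_Lu\|_{L^\infty}\lesssim\ep,\qquad\|\pa_zu\|_{L^\infty}\lesssim\frac{\ep L}t.
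\end{equation}
By \eqref{chain}, $\pa_xu_2=\pa_zU_2+\pa_z\tu_2-J^{-1}H_zDu_2$. The symbol of $\pa_z^2\Delta_L^{-1}$ is $r^2\le t^{-1}(r+\La/|\zeta|)$, so $\pa_zU_2\in W(\ep\La L/t^2)$ by Lemma \ref{lem-int}. By \eqref{f4}, $\|\pa_z\tu_2\|_{L^\infty}\lesssim\ep^2L^4/t^2$. Finally, \eqref{ell} gives $Du_2=-J\pa_zu_1+H_zDu_1=O(\ep L/t)$, so the last term is $O(\ep^2L/t^2)$. This proves (1).\smallskip

\noindent{\bf Step 3.} {\it Scattering and particle paths.} Let $f=\Om/J$ be the vorticity in the variables $(z,v)$. Since $f=\Om-hf$ and $h\in W(\ep)$, a Neumann series gives $f\in B(\ep)$. By Lemma \ref{lem-coord} and \eqref{evo},
\[
(\pa_t+V\pa_v)(f+\beta H)=-\beta V.
\]
So $\|\pa_t(f+\beta H)\|_{L^\infty}\lesssim\ep L^4/t^2$ by \eqref{phys}. Hence there exists $f_*$ with $\|f(t)-f_*\|_{L^\infty}\lesssim\ep L^4/t$, and $|\hat f_*|\lesssim\ep e^{-\lambda_*\La^s}$.

Given $(x,y)$, put $z=x-y$, and let $v$ be the unique solution of $v+H(t,z,v)=y$. Define
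\[
\Phi=-tH(t,z,v),\qquad f_\infty(x,y)=f_*(x-y,y).
\]
Then $z+tv=x+(t-1)y+\Phi$, and $t-1$ is the original time. By \eqref{phys}, $|\Phi|\lesssim\ep L^4$ and $|\pa_x\Phi|=t|H_z|/|1+H_v|\lesssim\ep$. Also $|f(t,z,v)-f(t,z,y)|\le\|f_v\|_{L^\infty}\|H\|_{L^\infty}\lesssim\ep L^4/t$. This proves (2).

Along the particle path starting from $(x,y)$, we have $z=x-y$, $v(1)=y$ and $\dot v=V$. By \eqref{phys}, $v(t)$ has a limit $Y_\infty$, and $|v(t)-Y_\infty|\lesssim\ep L^4/t$. Since $X=z+tv$ and $Y=v+H$, we obtain (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The function $\hat g$ is continuous, and $a:=\hat g(0,\eta_0)\neq0$ for some $\eta_0\neq0$. Letting $n\to\infty$ in \eqref{duhamel} gives
\begin{equation}\label{lin}
\hat\Om(t,k,\eta)=\ep e^{i\Theta}\hat g(k,\eta-k)+O(\ep^2).
\end{equation}
We will also use the first equation in \eqref{ell} in the form
\begin{equation}\label{curl}
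\Om=\pa_z(Ju_2)-D(u_1+H_zu_2).
\end{equation}

Let $0<\kappa<|\eta_0|/4$ and $R_t=\{|k|\le\kappa/t,\ |\eta-\eta_0|\le\kappa\}$. On $R_t$, \eqref{phase} gives $|\Theta|\le4|\beta|\kappa/\eta_0^2$. Choose $\kappa$ small and then $\ep$ small. By \eqref{lin}, $|\hat\Om-\ep a|\le\ep|a|/2$ on $R_t$ for all $t\ge1$.

Take a Schwartz function $\varphi$ with $\hat\varphi\ge0$, $\int\hat\varphi=1$ and $\operatorname{supp}\hat\varphi\subset R_1$, and put $\varphi_t(z,v)=\varphi(z/t,v)$. Then $\hat\varphi_t\ge0$ is supported in $R_t$ and has integral one, while $\|\nabla_L\varphi_t\|_{L^1}\lesssim t$. By \eqref{curl},
\[
\ep|a|\lesssim\Big|\iint\Om\,\overline{\varphi_t}\,dzdv\Big|\lesssim t\|u(t)\|_{L^\infty}.
\]
This is the first assertion.

For the second, \eqref{curl} gives $\|\hat\Om/|\zeta|\|_{L^2}\lesssim\|u\|_{L^2}$. The set $\{|\eta-\eta_0|\le\kappa,\ |\eta-kt|\le1/t\}$ has measure $4\kappa/t^2$, and $|\zeta|\lesssim1/t$ on it. For $\kappa,\ep$ small and $t$ large, \eqref{lin} gives $|\hat\Om|\ge\ep|a|/2$ on this set. Hence $\|u(t)\|_{L^2}\gtrsim\ep|a|\sqrt\kappa$ for all large $t$.
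\end{proof}

\end{document}
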